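\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Mbar}{\overline{M}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Hom}{Hom}

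\begin{document}

\title[Hyperbolic embeddings and rational curves]
{Hyperbolic embeddings of hypersurface complements and rigidity of rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we prove that the complement of a hypersurface of degree at most $2n$ in $\PP^n$ is never hyperbolically embedded, either in $\PP^n$ or in any other projective variety. The hypersurface may be reducible and have arbitrary singularities. This answers a question of Zaidenberg, who treated general hypersurfaces. The result follows from a rigidity theorem: in a hyperbolically embedded variety, a family of punctured rational curves which joins two general points has maximal variation of moduli. We also obtain a sharp lower bound for the logarithmic canonical degree of very free curves, and a lower bound for the size of the locus where hyperbolic embedding fails.
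\end{abstract}

\maketitle

\section{Introduction}

By Montel's theorem, the holomorphic maps from the disc to $\PP^1$ which omit three given points form a normal family, and two points are not enough. Kobayashi's notion of hyperbolic embedding \cite{Kob70} carries this property to higher dimensions, where it is the basis of the extension theorems of Picard type and of compactness theorems for spaces of holomorphic maps (see \cite{Kie73,Kob98,Nog}). It is also the form of hyperbolicity in Lang's conjecture on integral points of affine varieties (see \cite{Lang,JL}). In this paper we determine the degrees of the hypersurfaces of $\PP^n$ whose complement can be hyperbolically embedded.

The expected threshold is $2n+1$. The complement of at least $2n+1$ hyperplanes in general position is hyperbolically embedded in $\PP^n$ \cite{Duf,Green}, and Kobayashi's problem asks whether the same holds for a general hypersurface of degree $d\geq 2n+1$. Brotbek and Deng proved this for large $d$ \cite{BD}. According to the recent preprint \cite{KHC}, the complement of almost every hypersurface of degree $d\geq 2n+1$ is Kobayashi hyperbolic.

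In the other direction, Zaidenberg \cite{Z87} showed that a \emph{general} hypersurface of degree $d\leq 2n$ meets some line in at most two points, so that its complement contains $\C^*$. Snurnitsyn \cite{Snu} showed that the complement of any $2n$ \emph{hyperplanes} is not hyperbolic, as conjectured by Kiernan \cite{Kie69}. These results leave open the question, raised in Zaidenberg's survey \cite[Part II]{Z93}, of whether some special hypersurface $D$ of degree $d\leq 2n$ has hyperbolically embedded complement. One cannot answer it by specializing the general case. The lines of \cite{Z87} may converge to lines contained in $D$, and such lines are no obstruction, as arrangements of hyperplanes show.

Our first main result answers the question, and does so for all projective compactifications at once.

\begin{theoremA}[Corollary \ref{cor hypersurface}]
Let $D\subset\PP^n$ be any hypersurface of degree $d$. If $\PP^n\setminus D$ is hyperbolically embedded in some projective variety, then
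\[d\geq 2n+1.\]
Thus there is a hypersurface of degree $d$ in $\PP^n$ with hyperbolically embedded complement if and only if $d\geq 2n+1$.
\end{theoremA}

\begin{example}\label{ex product}
The choice of compactification matters. The variety $U=(\C\setminus\{0,1\})^n$ is the complement of $2n+1$ hyperplanes of $\PP^n$, and it is hyperbolically embedded in $(\PP^1)^n$. For $n\geq2$ it is not hyperbolically embedded in $\PP^n$. Indeed, as $c\to\infty$ the maps $z\mapsto(c,\dots,c,cz)$ send larger and larger annuli into $U$, and they converge on $\C^*$ to a parametrized line at infinity (see Proposition \ref{prop bubble in Sigma}).
\end{example}

To explain the proof, let $X$ be a projective variety of dimension $n\geq1$ and let $U\subset X$ be a dense Zariski open subset. A $d$-punctured rational curve in $U$ is a morphism $f:\PP^1\to X$ together with $d\geq3$ distinct marked points, outside of which $f$ takes values in $U$. Such curves are taken up to reparametrization. An irreducible family $S$ of them has a moduli map $S\to M_{0,d}$, which remembers only the marked points. We call $S$ connecting if two general points of $X$ lie on one of its members. Theorem A follows by applying the next result to the lines of $\PP^n$.

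\begin{theoremB}[Theorem \ref{thm rigidity}]
Suppose that $U$ is hyperbolically embedded in $X$, and let $S$ be a connecting family of $d$-punctured rational curves in $U$. Then $S\to M_{0,d}$ is generically finite onto its image. In particular,
\[2n-2\leq\dim S\leq d-3.\]
\end{theoremB}

The main step is a form of Mori's bend and break in which no point of $X$ is held fixed (Theorem \ref{thm break}). We add two free marked points to the curves of $S$ and pull back the class $H_1-H_2$ from $X\times X$, where $H_i$ is the hyperplane class of the $i$-th factor. Although this class has no positivity, its top self-intersection is nonzero. Hyperbolic embedding allows us to compactify the family using only stable pointed curves. On the compactified family the class $H_1-H_2$ comes, stratum by stratum, from $\Mbar_{0,d+2}$. Its powers therefore vanish above the dimension $d-1$ of that space, and $2n\leq d-1$.

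Two of the ingredients have well-known antecedents. The compactness statement is a version with varying domain of Noguchi's theorem \cite{Nog}, and bubbling in the presence of a boundary is studied in \cite{MP}. The difference of two evaluation classes on the space of stable maps was computed by Lee and Pandharipande \cite{LP}. We give direct proofs of the statements that we need.

The bound of Theorem A extends to all rationally connected manifolds.

\begin{theoremC}[Theorem \ref{thm very free}]
Let $Y$ be a smooth projective variety of dimension $n\geq1$ and let $D$ be a reduced divisor on $Y$. Suppose that $Y\setminus D$ is hyperbolically embedded in some projective variety, or that no stratum of $(Y,D)$ receives a nonconstant morphism from $\C^*$. Then every very free rational curve $C$ on $Y$ satisfies
\[(K_Y+D)\cdot C\geq n.\]
\end{theoremC}

This is sharp in every dimension. For comparison, if $D$ has simple normal crossings and no stratum receives a nonconstant morphism from $\C$, then $K_Y+D$ is nef \cite{LZ,MP}. The ampleness conjectured in \cite{LZ} for Brody hyperbolic pairs would give $(K_Y+D)\cdot C\geq1$.

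Finally, we return to the compactification $\PP^n$. Let $\Sigma\subset\PP^n$ be the closed set of points near which holomorphic discs in $\PP^n\setminus D$ have unbounded derivative (Definition \ref{def Sigma}). It is empty exactly when the complement is hyperbolically embedded in $\PP^n$.

\begin{theoremD}[Theorem \ref{thm locus}]
Let $D\subset\PP^n$ be any hypersurface of degree $d$, and let $\delta$ be an even integer with $\max(d,n+1)\leq\delta\leq2n$. Then every linear subspace of dimension $\delta-n-1$ meets a line contained in $\Sigma$. In particular, the Zariski closure of $\Sigma$ has dimension at least $2n+1-\delta$.
\end{theoremD}

\begin{remark}
The lines in Theorem D may lie in $D$, and we do not claim that $\PP^n\setminus D$ fails to be Kobayashi hyperbolic. In general, the failure of hyperbolic embedding need not be visible on entire curves. Javanpeykar and Levin \cite{JL} found a Brody hyperbolic smooth affine threefold which is not hyperbolically embedded in any projective variety.
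\end{remark}

\section{Pointed rational curves and their bubbles}\label{sec curves}

For this section and the next, fix a projective space $\PP^N$ and an integer $m\geq3$. Varieties are complex, reduced and irreducible.

\subsection{Families of pointed rational curves}

Let $\Mbar_{0,m}$ be the moduli space of stable $m$-pointed curves of genus zero \cite{Knu}. It is a projective variety of dimension $m-3$ with a universal curve $\cC\to\Mbar_{0,m}$. The dual trees of the curves divide it into finitely many locally closed strata. Over a stratum, $\cC$ is a union of trivial $\PP^1$-bundles, one for each vertex of the tree, glued along sections. The open stratum is $M_{0,m}$.

Consider the relative scheme of morphisms \cite[I.1.10]{Kol}
\[\cH_m=\Hom_{\Mbar_{0,m}}(\cC,\PP^N\times\Mbar_{0,m}),\]
with its reduced structure. Its connected components are quasi-projective. Its points are the isomorphism classes of triples $(C,p,f)$, where $(C,p)=(C,p_1,\dots,p_m)$ is a stable pointed curve of genus zero and $f:C\to\PP^N$ is a morphism. There are morphisms
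\[\pi:\cH_m\to\Mbar_{0,m},\qquad \ev_i:\cH_m\to\PP^N,\]
given by $\pi(C,p,f)=(C,p)$ and $\ev_i(C,p,f)=f(p_i)$. Set $\cH_m^\circ=\pi^{-1}(M_{0,m})$.

\begin{definition}
A {\bf family of $m$-pointed rational curves} is a locally closed subvariety $S\subset\cH_m^\circ$. Its closure in $\cH_m$ is denoted by $\overline S$.
\end{definition}

Forgetting the last two points defines a smooth morphism $\cH^\circ_{m+2}\to\cH^\circ_m$ whose fibres are irreducible surfaces. The preimage $S^+$ of $S$ is thus a family of $(m+2)$-pointed rational curves, and
\begin{equation}\label{eq dim plus}
\dim S^+=\dim S+2,\qquad \dim\pi(S^+)=\dim\pi(S)+2.
\end{equation}
Let $W(S)\subset\PP^N\times\PP^N$ be the closure of the image of $S^+$ under
\[e=(\ev_{m+1},\ev_{m+2}).\]
This is the variety of pairs of points joined by curves of $S$. Let $H_1$ and $H_2$ be the hyperplane classes of the two factors.

\begin{definition}
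The {\bf difference number} of $S$ is the intersection number
\[\nu(S)=(H_1-H_2)^{\dim W(S)}\cdot[W(S)].\]
\end{definition}

\begin{example}\label{ex connecting}
Suppose that $W(S)=X\times X$ for a projective variety $X\subset\PP^N$ of dimension $n$. Only the monomial $H_1^nH_2^n$ contributes, so
\[\nu(S)=(-1)^n\binom{2n}{n}(\deg X)^2\neq0.\]
\end{example}

\subsection{Bubbles}

We have required the pointed curve itself to be stable, and not merely the map. For this reason $\overline S$ need not be complete.

\begin{definition}\label{def bubble}
A {\bf bubble} of $S$ is a nonconstant morphism $g:\PP^1\to\PP^N$ for which there is a sequence of members of $S$, written in suitable coordinates as $(\PP^1,p^j,f_j)$, such that
\begin{enumerate}
\item for each $i$, the points $p_i^j$ converge to $0$ or to $\infty$ as $j\to\infty$, and
\item $f_j$ converges to $g$ uniformly on compact subsets of $\C^*$.
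\end{enumerate}
\end{definition}

Note that a bubble of $S^+$ is also a bubble of $S$.

\begin{proposition}\label{prop complete}
If $S$ has no bubble, then $\overline S$ is projective.
\end{proposition}

\begin{proof}
Suppose that the quasi-projective variety $\overline S$ is not projective. Choose a projective closure $\widehat S$ and a point $x\in\widehat S\setminus\overline S$. There are a smooth pointed curve $(B,0)$ and a morphism $B\to\widehat S$ which sends $0$ to $x$ and $B\setminus\{0\}$ into $S$. By stable reduction for maps \cite[\S4.2]{FP}, after shrinking $B$ and making a finite base change, the corresponding family over $B\setminus\{0\}$ extends to a family of stable maps. This consists of a flat projective family $\cX\to B$ of nodal curves of genus zero, disjoint sections $s_1,\dots,s_m$ avoiding the nodes, and a morphism $F:\cX\to\PP^N$. Stability means that each component of a fibre which is contracted by $F$ has at least three special points, that is, nodes or marked points.

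If the central fibre $\cX_0$ were stable as a pointed curve, then $B\setminus\{0\}\to S$ would extend to a morphism $B\to\overline S$, and we would have $x\in\overline S$. Hence $\cX_0$ has a component $R$ with at most two special points. By stability, $F|_R$ is not constant.

Replace $B$ by a small disc around $0$, and choose a holomorphic section $\tau$ of $\cX\to B$ through a nonspecial point of $R$. The line bundle $\cO(\tau)$ has degree one on $R$ and degree zero on the other components of $\cX_0$. On each fibre it is globally generated, with $h^0=2$ and $h^1=0$. Therefore it defines a holomorphic map $u:\cX\to\PP^1$. This map is an isomorphism on $R$ and on each fibre $\cX_t$ with $t\neq0$, and it contracts the other components of $\cX_0$ to the images of the nodes on $R$. Composing with a M\"obius transformation, we may assume that $u$ sends the special points of $R$ into $\{0,\infty\}$.

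The induced map $\cX\to\PP^1\times B$ is then biholomorphic over the complement of $\{0,\infty\}\times\{0\}$. It follows that, as $t\to0$, the maps $F\circ(u|_{\cX_t})^{-1}$ converge to $g=F\circ(u|_R)^{-1}$ uniformly on compact subsets of $\C^*$. Each $s_i(0)$ is a special point of $R$ or lies on another component, so $u(s_i(t))$ converges to $0$ or to $\infty$. Thus $g$ is a bubble of $S$.
\end{proof}

\section{The difference bundle and bend and break}\label{sec break}

\subsection{The difference bundle}

Fix two indices $a,b\in\{1,\dots,m\}$. The {\bf difference bundle} on $\cH_m$ is
\[L=\ev_a^*\cO(1)\otimes\ev_b^*\cO(-1).\]
Part (2) of the next proposition is the usual rigidity lemma. We include it because the same calculation proves both parts.

\begin{proposition}\label{prop difference}
Let $V\subset\cH_m$ be a projective subvariety.
\begin{enumerate}
\item There is a dense open subset $B\subset\pi(V)$ such that $L$ is trivial on $V\cap\pi^{-1}(B)$.
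\item The morphism $(\pi,\ev_a):V\to\Mbar_{0,m}\times\PP^N$ is finite.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a dense open subset $B\subset\pi(V)$ contained in a single stratum, and set $V_B=V\cap\pi^{-1}(B)$. For each vertex $v$ of the dual tree, the universal map gives a morphism $F_v:\PP^1\times V_B\to\PP^N$. Since $V_B$ is connected, there are an integer $k_v$ and a line bundle $N_v$ on $V_B$ with
\begin{equation}\label{eq box}
F_v^*\cO(1)\cong\cO(k_v)\boxtimes N_v.
\end{equation}
A node or marked point on this component is given by a morphism $\sigma:B\to\PP^1$. By \eqref{eq box}, evaluation at this point pulls $\cO(1)$ back to $\pi^*\sigma^*\cO(k_v)\otimes N_v$. Hence the line bundles attached to two special points of the same component differ by a pullback from $B$. The points $p_a$ and $p_b$ are linked by a chain of special points in which consecutive points lie on a common component. So $L|_{V_B}$ is the pullback of a line bundle on $B$, and (1) follows by shrinking $B$.

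For (2), it suffices to show that $(\pi,\ev_a)$ is not constant on any projective curve $T\subset V$. Suppose that it is, and apply \eqref{eq box} to $T$. Now $B$ is a single point $(C,p)$. Evaluating at the nodes shows that the bundles $N_v$ are all isomorphic, and evaluating at $p_a$ shows that they are trivial. Thus the universal map $C\times T\to\PP^N$ contracts $\{c\}\times T$ for every $c\in C$. All points of $T$ then represent the same triple $(C,p,f)$, which is absurd.
\end{proof}

\begin{corollary}\label{cor vanishing}
Let $V\subset\cH_m$ be a projective subvariety of dimension $k$ with $\dim\pi(V)<k$. Suppose that each of the line bundles $L_1,\dots,L_k$ is either $L$ or a pullback from $\Mbar_{0,m}$. Then
\[L_1\cdots L_k\cdot[V]=0.\]
\end{corollary}

\begin{proof}
We use induction on $k\geq1$. In both cases $L_k$ is trivial on $V\cap\pi^{-1}(B)$ for some dense open subset $B\subset\pi(V)$. A trivialization is a rational section of $L_k|_V$, and its divisor gives
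\[c_1(L_k)\cap[V]=\sum_j n_j[V_j],\qquad \dim V_j=k-1,\quad\pi(V_j)\subset\pi(V)\setminus B.\]
If $k=1$, then $\pi(V)$ is a point and the sum is empty. If $k>1$, then $\dim\pi(V_j)\leq\dim\pi(V)-1<k-1$, and the induction hypothesis applies to each $V_j$.
\end{proof}

\subsection{Bend and break without a fixed point}

\begin{theorem}\label{thm break}
Let $S$ be a family of $m$-pointed rational curves with $\nu(S)\neq0$. If $S$ has no bubble, then $\dim\pi(S)=\dim S$. In particular,
\[\dim W(S)-2\leq\dim S\leq m-3.\]
\end{theorem}

\begin{proof}
The family $S^+$ has no bubble, so its closure $V\subset\cH_{m+2}$ is projective by Proposition \ref{prop complete}. Write $W=W(S)$, $w=\dim W$ and $\dim V=w+s$. The morphism $e:V\to W$ is surjective, so $s\geq0$ and every fibre of $e$ has dimension at least $s$.

Let $A$ be a very ample line bundle on $\Mbar_{0,m+2}$ and let $A_1,\dots,A_s$ be general members of $|A|$. The class $c_1(\pi^*A)^s\cap[V]$ is represented by an effective $w$-cycle $\Gamma$ with support $V\cap\pi^{-1}(A_1\cap\dots\cap A_s)$; if $s=0$, then $\Gamma=[V]$. By Proposition \ref{prop difference}(2), the morphism $\pi$ is finite on each fibre of $e$. The image of such a fibre is therefore a closed subset of dimension at least $s$, and it meets $A_1\cap\dots\cap A_s$. Hence the support of $\Gamma$ maps onto $W$, and $e_*\Gamma=r[W]$ for some integer $r\geq1$.

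Let $L$ be the difference bundle of the last two marked points. Since $c_1(L)=e^*(H_1-H_2)$, the projection formula gives
\[L^w\cdot(\pi^*A)^s\cdot[V]=(H_1-H_2)^w\cdot e_*\Gamma=r\,\nu(S)\neq0.\]
By Corollary \ref{cor vanishing}, $\dim\pi(V)=\dim V$. Now \eqref{eq dim plus} gives $\dim\pi(S)=\dim S$. The two inequalities follow from $w\leq\dim V=\dim S+2$ and $\dim M_{0,m}=m-3$.
\end{proof}

\section{Hyperbolic embeddings and rigidity}\label{sec rigidity}

For this section, let $X\subset\PP^N$ be a projective variety of dimension $n\geq1$, possibly singular, and let $U\subset X$ be a dense Zariski open subset. The unit disc is denoted by $\Delta$, and tangent vectors are measured in the Fubini--Study metric.

\subsection{The degeneracy locus}

Recall that $U$ is {\bf hyperbolically embedded} in $X$ if any two distinct points of $X$ have neighbourhoods whose intersections with $U$ are at positive Kobayashi distance in $U$. We use the standard equivalent condition (see \cite{Kie73} and \cite[\S3.3]{Kob98}): there is a constant $c$ such that $|h'(0)|\leq c$ for every holomorphic map $h:\Delta\to U$.

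\begin{definition}\label{def Sigma}
The {\bf degeneracy locus} $\Sigma=\Sigma(U,X)$ is the set of points $x\in X$ for which there are holomorphic maps $h_j:\Delta\to U$ with $h_j(0)\to x$ and $|h_j'(0)|\to\infty$.
\end{definition}

The set $\Sigma$ is closed in the classical topology. Since $X$ is compact, $U$ is hyperbolically embedded in $X$ if and only if $\Sigma=\emptyset$.

\begin{definition}
Let $d\geq3$. A {\bf family of $d$-punctured rational curves in $U$} is a family $S$ of $d$-pointed rational curves all of whose members satisfy $f(C\setminus\{p_1,\dots,p_d\})\subset U$. It is {\bf connecting} if $W(S)=X\times X$.
\end{definition}

\begin{proposition}\label{prop bubble in Sigma}
Let $g:\PP^1\to X$ be a nonconstant morphism. Suppose that $g|_{\C^*}$ is a locally uniform limit of holomorphic maps $f_j:\C^*\to X$, and that each compact subset of $\C^*$ is sent into $U$ by $f_j$ for all large $j$. Then $g(\PP^1)\subset\Sigma$.

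In particular, this holds if $g(\C^*)\subset U$, and it holds if $g$ is a bubble of a family of punctured rational curves in $U$.
\end{proposition}

\begin{proof}
Let $z\in\C^*$ be a point with $g'(z)\neq0$, and let $\rho>0$. For large $j$, the map $h_j(\zeta)=f_j(z\exp(\rho\zeta))$ sends $\Delta$ into $U$. Moreover $h_j(0)\to g(z)$ and $|h_j'(0)|\to\rho\,|z|\,|g'(z)|$. Since $\rho$ is arbitrary, $g(z)\in\Sigma$. These points $z$ are dense in $\PP^1$ and $\Sigma$ is closed, so $g(\PP^1)\subset\Sigma$.
\end{proof}

Families of punctured curves will be produced as follows.

\begin{proposition}\label{prop make family}
Let $T$ be a variety and let $d\geq3$. Let $E\subset\PP^1\times T$ be a Zariski closed subset with at most $d$ points over a general point of $T$, and let $\Phi:(\PP^1\times T)\setminus E\to U$ be a morphism. Then there are a variety $T'$, an \'etale morphism $T'\to T$, a family $S$ of $d$-punctured rational curves in $U$, and a surjective morphism $T'\to S$ which sends a point over $t\in T$ to a triple whose map extends $\Phi(\cdot,t)$. Moreover, $W(S)$ is the closure of the set of pairs $(\Phi(y,t),\Phi(z,t))$.
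\end{proposition}

\begin{proof}
Shrink $T$ so that it is smooth. The indeterminacy locus of $\Phi:\PP^1\times T\dashrightarrow X$ has codimension at least two, so it does not dominate $T$. Shrinking $T$ again, we may assume that $\Phi$ extends to a morphism $\PP^1\times T\to X$. After adding constant sections to $E$ and shrinking once more, $E\to T$ is finite \'etale of degree $d$. On a connected finite \'etale cover $T'$ it becomes a union of $d$ disjoint sections, and we obtain a morphism $T'\to\cH_d^\circ$. Its image contains a dense open subset $S$ of its closure, and we replace $T'$ by the preimage of $S$. The last assertion holds because $T'\to T$ is dominant and $\PP^1\times\PP^1\times T$ is irreducible.
\end{proof}

\subsection{Connecting families and hypersurface complements}

\begin{theorem}\label{thm rigidity}
Suppose that $U$ is hyperbolically embedded in $X$, and let $S$ be a connecting family of $d$-punctured rational curves in $U$. Then $\dim\pi(S)=\dim S$, and
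\[2n-2\leq\dim S\leq d-3.\]
\end{theorem}

\begin{proof}
Since $\Sigma=\emptyset$, the family $S$ has no bubble by Proposition \ref{prop bubble in Sigma}. By Example \ref{ex connecting}, $\nu(S)\neq0$. Now apply Theorem \ref{thm break}, with $\dim W(S)=2n$.
\end{proof}

Theorem A is the case of the next corollary in which $\varphi$ is an isomorphism. The existence statement in Theorem A is given by $d$ hyperplanes in general position \cite{Duf,Green}.

\begin{corollary}\label{cor hypersurface}
Suppose that $U$ is hyperbolically embedded in $X$. Let $D\subset\PP^k$ be any hypersurface of degree $d$, and let $\varphi:\PP^k\setminus D\to U$ be a dominant morphism. Then $d\geq2n+1$.
\end{corollary}

\begin{proof}
If $d\leq2$, then restricting $\varphi$ to a general line gives a nonconstant morphism $\C^*\to U$. This contradicts Proposition \ref{prop bubble in Sigma}, so $d\geq3$.

Let $T$ be the variety of pairs $(v_0,v_1)$ of linearly independent vectors in $\C^{k+1}$. Let $E\subset\PP^1\times T$ be the preimage of $D$ under
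\begin{equation}\label{eq lines}
([z_0:z_1],(v_0,v_1))\longmapsto[z_0v_0+z_1v_1],
\end{equation}
and let $\Phi$ be the composition of \eqref{eq lines} with $\varphi$. A general line meets $D$ in at most $d$ points, so Proposition \ref{prop make family} gives a family $S$ of $d$-punctured rational curves in $U$. Any two points of $\PP^k$ lie on a line and $\varphi$ is dominant, so $S$ is connecting. Theorem \ref{thm rigidity} gives $2n-2\leq d-3$.
\end{proof}

\begin{example}\label{ex product again}
In Theorem \ref{thm rigidity} it is not enough that the curves cover $X$. Take $U=(\C\setminus\{0,1\})^n$ and $X=(\PP^1)^n$ as in Example \ref{ex product}. The fibres of a projection $X\to(\PP^1)^{n-1}$ form a family of $3$-punctured curves of dimension $n-1$ with constant moduli. On the other hand, the curves $z\mapsto(a_1z+b_1,\dots,a_nz+b_n)$ with general coefficients form a connecting family with $d=2n+1$ and $\dim S=2n-2$. So both inequalities of the theorem are sharp.
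\end{example}

\subsection{Very free curves}

Let $Y$ be a smooth projective variety and let $D$ be a reduced divisor on $Y$ with irreducible components $D_1,\dots,D_l$. We do not assume that $D$ has normal crossings. The {\bf strata} of $(Y,D)$ are the sets
\[\bigcap_{i\in I}D_i\setminus\bigcup_{i\notin I}D_i,\qquad I\subset\{1,\dots,l\},\]
where $I=\emptyset$ gives $Y\setminus D$. A morphism $f:\PP^1\to Y$ is {\bf very free} if $f^*T_Y$ is ample.

\begin{theorem}\label{thm very free}
Let $\dim Y=n\geq1$, and assume one of the following:
\begin{enumerate}
\item $U=Y\setminus D$ is hyperbolically embedded in a projective variety $X$;
\item every morphism from $\C^*$ to a stratum of $(Y,D)$ is constant.
\end{enumerate}
Then $\deg f^*(K_Y+D)\geq n$ for every very free morphism $f:\PP^1\to Y$.
\end{theorem}

\begin{proof}
In case (2), set $X=Y$ and $U=Y\setminus D$. We first check that, in both cases, a family of punctured rational curves in $U$ has no bubble. In case (1) this follows from Proposition \ref{prop bubble in Sigma}. In case (2), let $g=\lim f_j$ be a bubble, and suppose that $g(z)\in D_i$ for some $z\in\C^*$. Let $\psi$ be a local equation of $D_i$ at $g(z)$. For large $j$, the functions $\psi\circ f_j$ have no zero on a fixed small disc around $z$. By Hurwitz's theorem $\psi\circ g$ vanishes identically, so $g(\PP^1)\subset D_i$. Thus $g(\C^*)$ lies in a single stratum, contrary to (2).

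Let $d=\deg f^*D$. Since $H^1(\PP^1,f^*T_Y)=0$, the scheme $\Hom(\PP^1,Y)$ is smooth at $f$, of dimension $n-\deg f^*K_Y$ \cite[\S II.1]{Kol}. Let $T$ be a smooth irreducible open neighbourhood of $f$. Since $f$ is very free, the evaluation map $\PP^1\times\PP^1\times T\to Y\times Y$ is dominant \cite[Proposition 4.8]{Deb}. So a general member of $T$ does not map into $D$, and it sends at most $d$ points to $D$. In both cases every morphism $\C^*\to U$ is constant, hence $d\geq3$.

Apply Proposition \ref{prop make family} to the universal map $\PP^1\times T\to Y$, with $E$ the preimage of $D$. We obtain a connecting family $S$ of $d$-punctured rational curves in $U$ and a surjection $T'\to S$. If two points of $T'$ have the same image in $S$, then the corresponding maps $\PP^1\to Y$ differ by an automorphism of $\PP^1$. The fibres of $T'\to S$ therefore have dimension at most three. By Example \ref{ex connecting} and Theorem \ref{thm break},
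\[n-\deg f^*K_Y-3\leq\dim S\leq d-3,\]
which is the required inequality.
\end{proof}

\begin{example}
Equality holds for lines in $\PP^n$ when $D$ is a union of $2n+1$ hyperplanes in general position. It also holds for curves of multidegree $(1,\dots,1)$ in Example \ref{ex product again}. Both pairs satisfy (1) and (2).
\end{example}

\section{The degeneracy locus of a hypersurface complement}\label{sec locus}

For this section, let $D\subset\PP^n$ be a hypersurface of degree $d\leq2n$, and let $\Sigma$ be the degeneracy locus of $U=\PP^n\setminus D$ in $\PP^n$. By Corollary \ref{cor hypersurface}, $\Sigma$ is not empty. To locate it, we apply Theorem \ref{thm break} to families of lines which need not be connecting.

\begin{theorem}\label{thm locus}
Let $\delta$ be an even integer with $\max(d,n+1)\leq\delta\leq2n$. Then every linear subspace $\Lambda\subset\PP^n$ of dimension $\delta-n-1$ meets a line contained in $\Sigma$.
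\end{theorem}

We first record a consequence. An algebraic subset of dimension at most $2n-\delta$ is disjoint from a general $\Lambda$, so the theorem gives the following bound.

\begin{corollary}\label{cor locus}
Let $n+1\leq d\leq2n$, and let $Z\subset\PP^n$ be a Zariski closed subset containing $\Sigma$. Then $\dim Z\geq2n+1-d$ if $d$ is even, and $\dim Z\geq2n-d$ if $d$ is odd.
\end{corollary}

\begin{proof}[Proof of Theorem \ref{thm locus}]
If $d\leq2$, then every line not contained in $D$ lies in $\Sigma$ by Proposition \ref{prop bubble in Sigma}, and $\Sigma=\PP^n$. So assume $d\geq3$. The lines contained in $\Sigma$ form a compact set, so the subspaces $\Lambda$ which meet one of them form a closed subset of the Grassmannian. We may therefore assume that $\Lambda\not\subset D$.

Apply Proposition \ref{prop make family} to the map \eqref{eq lines}, where now $T$ is the variety of linearly independent pairs $(v_0,v_1)$ in $\C^{n+1}$ with $[v_0]\in\Lambda$. We obtain a family $S$ of $d$-punctured lines in $U$, all of which meet $\Lambda$. The variety $W=W(S)$ is the closure of the set of pairs of distinct points which span a line meeting $\Lambda$.

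Set $q=2n-\delta$, so that $\Lambda$ is defined by $q+1$ independent linear forms $\lambda_0,\dots,\lambda_q$. The line through distinct points $x$ and $y$ meets $\Lambda$ if and only if the matrix with rows $(\lambda_i(x),\lambda_i(y))$ has rank at most one. This determinantal locus is reduced and irreducible of codimension $q$, and it is not contained in the diagonal. Hence it equals $W$, and $\dim W=\delta$. By the Thom--Porteous formula \cite[\S14.4]{Ful},
\[[W]=\sum_{i=0}^qH_1^iH_2^{q-i}.\]
Taking the coefficient of $H_1^nH_2^n$, and using $\delta-1=n+(n-q-1)$, we find
\begin{equation}\label{eq nu lines}
\nu(S)=(H_1-H_2)^{\delta-1}\big(H_1^{q+1}-H_2^{q+1}\big)=(-1)^n\binom{\delta-1}{n}\big(1+(-1)^q\big).
\end{equation}
This is nonzero, because $q$ is even and $\delta-1\geq n$.

Since $\dim W-2=\delta-2>d-3$, Theorem \ref{thm break} shows that $S$ has a bubble $g=\lim f_j$. After passing to a subsequence, the lines $f_j(\PP^1)$ converge to a line $\ell$, which meets $\Lambda$. The map $g$ is nonconstant and takes values in $\ell$, so $g(\PP^1)=\ell$. By Proposition \ref{prop bubble in Sigma}, $\ell\subset\Sigma$.
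\end{proof}

\begin{remark}
The complement of $n+2$ hyperplanes in general position is hyperbolically embedded in $\PP^n$ modulo finitely many diagonal hyperplanes \cite{KK}. So the bound of Corollary \ref{cor locus} is attained when $d=n+2$ is even. For odd $\delta$ the number \eqref{eq nu lines} vanishes, and we do not know whether $\dim Z\geq2n+1-d$ also holds for all odd $d$ in this range. Theorems A, B and C involve no parity condition.
\end{remark}

\end{document}
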